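\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts,hyperref}
\usepackage{times}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\SS{\mathbb S}
\def\p{\partial}
\def\ve{\varepsilon}
\def\ls{\lesssim}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{The massive modes and nonlinear instability of Kerr black holes on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

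\begin{abstract}
For small solutions of nonlinear wave equations on $\R^3\times\T$, the non-zero Fourier modes decay quickly and the zero mode decides global existence. We show that this principle fails for the Einstein vacuum equations near a black hole. Let $K$ be a closed, linearly stable, Ricci-flat manifold of dimension at least three, such as a flat torus or a Calabi--Yau manifold. Then the product of $K$ with any rotating subextremal Kerr black hole is nonlinearly unstable, however small $K$ and the rotation are. We also prove the nonlinear Gregory--Laflamme instability of Schwarzschild$\,\times\,\T$ for long circles. In both cases we construct a vacuum metric which tends exponentially to the product as $t\to-\infty$, and whose curvature at a later time is not that of any product. The proof uses growing Klein--Gordon modes on Kerr for every mass, a Fredholm estimate for the stationary problem, and an explicit correction of the gauge by operators on $K$.
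\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the Einstein vacuum equations
\begin{equation}\label{EE}
\Ric(g)=0
\end{equation}
near the product $g_0=g_{M,a}+g_K$ of a Kerr metric and a closed connected Ricci-flat Riemannian manifold $(K,g_K)$. Let $0\le a<M$ and
\[
\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\qquad \varrho^2=r^2+a^2\cos^2\theta,\qquad r_-<r_+.
\]
In ingoing coordinates $(v,r,\theta,\varphi^*)$ the Kerr metric is given by
\begin{equation}\label{Kerr}
\varrho^2g_{M,a}^{-1}=\Delta\p_r^2+2\big((r^2+a^2)\p_v+a\p_{\varphi^*}\big)\p_r+\p_\theta^2
+\frac{(\p_{\varphi^*}+a\sin^2\theta\,\p_v)^2}{\sin^2\theta}.
\end{equation}
Take a cutoff $0\le\chi_0(r)\le1$ which equals $0$ for $r\le3M$ and $1$ for $r\ge4M$, and set
\[
t=v-\int\Big(1-\chi_0+\chi_0\frac{r^2+a^2}{\Delta}\Big)dr,\qquad
\varphi=\varphi^*-\int\chi_0\frac a\Delta\,dr .
\]
For $r\ge4M$ these are Boyer--Lindquist coordinates. Fix $r_0\in(r_-,r_+)$. We work on
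\[
\cM=\R_t\times\Sigma,\qquad \Sigma=[r_0,\infty)\times\SS^2\times K .
\]
By \eqref{Kerr}, the slices $t=\mathrm{const}$ are spacelike. So is the boundary $r=r_0$, which lies inside the black hole.

Tensors on $\cM$ are measured by their components in the Cartesian coordinates associated with $(t,r,\theta,\varphi)$, and by $g_K$ in the directions of $K$. Put $\|u\|_{j,k}=\|r^ku\|_{H^j(\Sigma)}$. We write $U=\cO(e^{\beta t})$ if, for all $i,j,k$,
\[
\|\p_t^iU(t)\|_{j,k}\le C_{ijk}e^{\beta t}\qquad\text{as }t\to-\infty .
\]

\begin{definition}\label{def:fibre}
The Ricci-flat manifold $K$ is \emph{linearly stable} if its Lichnerowicz Laplacian on symmetric $2$-tensors is nonnegative.
\end{definition}

This holds whenever a cover of $K$ has a nonzero parallel spinor \cite{DWW}. Hence it holds for flat, Calabi--Yau, $G_2$ and $\mathrm{Spin}(7)$ manifolds. It is the hypothesis on $K$ used in \cite{ABWY}.

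\begin{definition}\label{def:unstable}
We call $g_0$ \emph{nonlinearly unstable} if there are $\gamma,\ve_0>0$, a smooth solution $g$ of \eqref{EE} on $\cM\cap\{t\le t_0\}$, and a point $p$ of this region with $r(p)>2M$, such that:
\begin{itemize}
\item[(i)] $g-g_0=\cO(e^{\gamma t})$;
\item[(ii)] if a metric $g'$ near $p$ is isometric to the product of a Lorentzian $4$-manifold and a Riemannian manifold, then $\sum_{j\le2}|\nabla^j(g-g')|(p)\ge\ve_0$.
\end{itemize}
\end{definition}

To see this as a statement about the Cauchy problem, take the data of $g$ on $t=-T$ with $T$ large. They solve the constraint equations. They are $O(e^{-\gamma T})$-close to the data of $g_0$ in every norm $\|\cdot\|_{j,k}$, and they have the same mass and angular momentum. Their development contains $p$. There it is at distance at least $\ve_0$ from every product, and $\ve_0$ does not depend on $T$. No change of the Kerr parameters, of the metric on $K$, or of the coordinates on the product removes this distance.

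Our main results are the following.

\begin{theorem}\label{thm1}
Let $K$ be closed, Ricci-flat and linearly stable. Then $g_0=g_{M,a}+g_K$ is nonlinearly unstable in each of the following cases.

$(A_1)$ $0<a<M$ and $\dim K\ge3$.

$(A_2)$ $a=0$, and the Laplacian on functions on $K$ has an eigenvalue $\mu^2$ with $\frac3{20M}\le\mu\le\frac2{5M}$. This holds for $K=\R/(2\pi R\Z)$ whenever $R\ge\frac52M$.
\end{theorem}

The second result concerns the quasilinear wave equation
\begin{equation}\label{QWE}
\Box_{g_0}u=Q^{bc}(u,\nabla u)\nabla_b\nabla_cu+S(u,\nabla u)\qquad\text{on }\cM .
\end{equation}
Here $Q$ vanishes and $S$ vanishes to second order at $(u,\nabla u)=0$. Both may depend on the point of $\cM$, provided that they are invariant under $\p_t$ and $\p_\varphi$, smooth, and bounded with all derivatives near $(u,\nabla u)=0$.

\begin{theorem}\label{thm2}
Let $0<a<M$, and let $K$ be any closed connected Riemannian manifold of positive dimension, for instance a circle of any length. Then \eqref{QWE} has a smooth solution $u\not\equiv0$ on some region $\{t\le t_0\}$ with $u=\cO(e^{\gamma t})$, $\gamma>0$. Moreover $\nabla u$ does not vanish identically in $r>2M$. In particular, arbitrarily small, rapidly decreasing data lead to solutions of a fixed size.
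\end{theorem}

\begin{remark}
In $(A_1)$ there is no relation between $M$, $a$ and the size of $K$. For $a\ll M$ the Kerr metric is nonlinearly stable in four dimensions \cite{KS,GKS}. Thus the stability of slowly rotating black holes is lost in every Calabi--Yau compactification of the vacuum equations.
\end{remark}

\begin{remark}
Hou, Tao and Yin \cite{HTY} prove global existence and decay on $\R^3\times\T$ under a partial null condition, which restricts only the self-interaction of the zero mode. By Theorem \ref{thm2}, no condition on the nonlinearity gives such a result when Minkowski space is replaced by a rotating Kerr space-time. This applies in particular to the relativistic membrane equation.
\end{remark}

\begin{remark}
The numbers $\gamma$ and $\ve_0$ depend on $g_0$ and may be very small. We do not determine the final state of the solutions. Theorem \ref{thm1} also leaves open the rotating case with $\dim K\le2$, and Schwarzschild times a short circle.
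\end{remark}

We now review related work. On $\R^{1+3}\times\T$, expansion in the periodic variable turns a wave equation into one massless equation and infinitely many Klein--Gordon equations. The massive modes decay like $t^{-3/2}$, and this underlies the global existence theorems in \cite{HS,HTY}; see \cite{HTY2,HTY3} for $\R^2\times\T$. For \eqref{EE}, Huneau, Stingo and Wyatt \cite{HSW} proved the stability of $\R^{1+3}\times\T$. Andersson, Blue, Wyatt and Yau \cite{ABWY} proved the stability of $\R^{1+n}\times K$ for $n\ge9$ and conjectured it for $n=3$. These works aim to show that compact extra dimensions are compatible with four-dimensional physics, so the next question is the stability of the four-dimensional black holes.

Two linear mechanisms are known to act against it. Gregory and Laflamme \cite{GL} found growing modes on Schwarzschild$\,\times\,\T$ for long circles. Collingbourne \cite{Co} proved their existence, and the nonlinear evolution was studied numerically in \cite{LP}. The second mechanism is the superradiant growth of massive fields on Kerr \cite{ZE,De}. That it should destabilize rotating black strings and branes was proposed in the physics literature \cite{MP,CL}. Shlapentokh-Rothman \cite{SR} constructed growing Klein--Gordon modes for an open set of masses. To our knowledge, neither mechanism had been shown to give nonlinear instability for \eqref{EE}.

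Let us describe the proof. A transverse traceless eigentensor of $K$ turns a Klein--Gordon mode on Kerr into a linearized vacuum perturbation. Its mass is prescribed by $K$, so we need growing modes for \emph{every} mass. They are constructed in Section \ref{sect3}, as rigorous versions of the bound states of \cite{ZE,De}.

We then build a solution to all orders in $e^{\gamma t}$ and remove the error by an energy estimate from $t=-\infty$. Approximate solutions of high order go back to Grenier \cite{Gr} in instability problems. Related constructions of vacuum metrics from infinity appear in \cite{DHR,Hi}. Two points need care.

First, we do not know that our mode is the fastest one, so the higher order terms may be resonant. In Section \ref{sect4} we show that the stationary resolvent is meromorphic, adapting the red-shift method of Vasy \cite{Va} and Warnick \cite{Wa}. Resonances then produce only powers of $t$.

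Second, the usual argument for propagating the harmonic gauge fails. The gauge one-form solves a wave equation on the product, and this equation has growing modes of its own. In Section \ref{sect5} we cancel its massive part with operators acting on $K$ alone, in the spirit of the Fierz--Pauli theory of massive gravitons. Its massless part vanishes by mode stability in four dimensions.

\medskip
Notations:
\begin{itemize}
\item $\nabla$ is the connection of $g_0$ and $\Box=\nabla^b\nabla_b$. Indices $\alpha,\beta$ refer to Kerr, $A,B$ to $K$, and $b,c,\dots$ to both.
\item $\cL$ is the Lichnerowicz operator of $g_0$. It equals $-\Box$ on functions and one-forms, and $(\cL h)_{bc}=-\Box h_{bc}-2R_{bdce}h^{de}$. The corresponding operator of $K$ is $\cL_K$.
\item $(\delta h)_c=-\nabla^bh_{bc}$, $(\delta^*V)_{bc}=\nabla_{(b}V_{c)}$ and $Gh=h-\frac12(\tr h)g_0$. The operators $\delta_K,\delta_K^*$ are defined likewise on $K$.
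\item $\cS_m$, $m\in\Z$, is the space of smooth complex $t$-independent tensor fields $u$ on $\cM$, of a given type, with all $\|u\|_{j,k}$ finite and with Lie derivative $imu$ along $\p_\varphi$.
\item $P(\zeta)u=e^{i\zeta t}\cL(e^{-i\zeta t}u)$ for $u\in\cS_m$ and $\zeta\in\mathbb C$.
\end{itemize}

\section{Preliminaries}\label{sect2}

\subsection{Some basic facts}

Since $g_0$ is Ricci-flat, the linearized Ricci operator is
\begin{equation}\label{DRic}
D\Ric(h)=\tfrac12\cL h-\delta^*\delta Gh,
\end{equation}
and $\cL$ commutes with $\delta$ and $G$; see \cite{Be}. The map $G$ is invertible. On each block $h_{\alpha\beta}$, $h_{\alpha A}$, $h_{AB}$, and on $V_\alpha$, $V_A$, the operator $\cL$ is the sum of the Lichnerowicz operator of Kerr and $\cL_K$. Hence $\cL$ commutes with $\cL_K$, with the gradient of functions along $K$, and with $\delta_K$ and $\delta_K^*$. By Bochner's formula, the Killing, harmonic and parallel one-forms on $K$ coincide.

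We use two known results on Kerr itself, that is, with $K$ a point.

\begin{lemma}[Andersson--H\"afner--Whiting \cite{AHW}, based on Whiting \cite{Wh}]\label{lem:AHW}
Let $0\le a<M$ and $\Im\zeta>0$. For every compactly supported one-form $f\in\cS_m$ on Kerr, there is $u\in\cS_m$ with $P(\zeta)u=f$.
\end{lemma}

In \cite{AHW} this is the invertibility of the one-form wave operator on outgoing modes. For $\Im\zeta>0$, an outgoing solution decays exponentially on $t=\mathrm{const}$.

\begin{lemma}[Collingbourne \cite{Co}]\label{lem:GL}
Let $a=0$ and $\frac3{20M}\le\mu\le\frac2{5M}$. There are $\gamma>0$ and a nonzero, real, spherically symmetric, symmetric $2$-tensor $B_0\in\cS_0$ on Schwarzschild such that $B=e^{\gamma t}B_0$ satisfies
\[
\cL B+\mu^2B=0,\qquad \delta B=0,\qquad \tr B=0 .
\]
\end{lemma}

In \cite{Co} the tensor $e^{i\mu y}B$ is constructed on $r\ge2M$, smooth up to the future horizon and exponentially decaying. It solves a system of ODEs with analytic coefficients and a regular singular point at $r=2M$. Therefore it is analytic there and extends to $r\ge r_0$, together with the three identities.

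\subsection{Solutions from $t=-\infty$}

Consider, for a tensor field $U$ and $z\in\cM$, the system
\begin{equation}\label{system}
A^{bc}(z,U,\nabla U)\nabla_b\nabla_cU+F(z,U,\nabla U)=f,\qquad F(z,0,0)=0,
\end{equation}
where $A$ and $F$ are smooth and bounded with all derivatives near $(U,\nabla U)=0$. Suppose that $A$ is uniformly close to $g_0^{-1}$. Then $r=r_0$ is a spacelike future boundary, no boundary condition is needed, and the standard local theory applies \cite[Chapter 6]{Ho}. For $E_k=\|U\|_{k+1,k}+\|\p_tU\|_{k,k}$ it gives
\begin{equation}\label{energy}
E_k(t)\le C_ke^{C_k(t-t_1)}E_k(t_1)+C_k\int_{t_1}^te^{C_k(t-s)}\|f(s)\|_{k,k}\,ds,\qquad t\ge t_1 .
\end{equation}
This holds for all $k\ge k_1$ as long as $E_{k_1}$ stays small, where $k_1$ depends only on the dimension, and the solution continues as long as this is the case. For linear systems no smallness is needed. The weight $r^k$ is harmless because its logarithm has bounded derivatives.

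\begin{lemma}\label{lem:exact}
Suppose that $A(z,0,0)\to g_0^{-1}$ uniformly as $t\to-\infty$, and that $f=\cO(e^{\beta t})$ for every $\beta$. Then \eqref{system} has a smooth solution on some region $\{t\le t_0\}$ with $U=\cO(e^{\beta t})$ for every $\beta$. If the system is linear and $f=0$, then every such solution vanishes.
\end{lemma}

\begin{proof}
Let $U_n$ be the solution which vanishes for $t\le-n$, with $f$ multiplied by a cutoff which is $0$ for $t\le-n$ and $1$ for $t\ge1-n$. For $\beta>C_k$, \eqref{energy} gives $E_k(t)\le C_{k,\beta}e^{\beta t}$, uniformly in $n$, as long as $E_{k_1}$ is small. Taking $k=k_1$, a continuity argument shows that $U_n$ exists up to a time $t_0$ independent of $n$. The bounds then hold for every $k$, and the equation bounds the higher time derivatives. A subsequence converges to the required solution. For the last assertion, let $t_1\to-\infty$ in \eqref{energy}.
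\end{proof}

\section{The growing modes of the Klein--Gordon equation}\label{sect3}

\begin{lemma}\label{lem:mode}
Let $0<a<M$ and $\mu>0$, and fix an integer $m$ with $am>(r_+^2+a^2)\mu$. Then there are $\omega$ with $\Im\omega>0$ and a nonzero function $f_0\in\cS_m$ on Kerr such that $f=e^{-i\omega t}f_0$ solves $\Box f=\mu^2f$.
\end{lemma}

\begin{proof}
Let $\ell$ be a large integer and $N=\sqrt{\ell(\ell+1)}$. All constants below are independent of $\ell$.

Consider $-\Delta_{\SS^2}+a^2(\mu^2-\omega^2)\cos^2\theta$ on functions $\Theta(\theta)e^{im\varphi}$. It is a bounded perturbation of an operator whose gaps at $N^2$ tend to infinity. So for $|\omega-\mu|\le1$ it has a simple eigenvalue $\lambda(\omega)=N^2+O(1)$, which is holomorphic in $\omega$, is real for real $\omega$, and satisfies $\lambda'=O(1)$.

Put $H=(r^2+a^2)\omega-am$. By \eqref{Kerr}, $f=e^{-i\omega v+im\varphi^*}\Theta(\theta)F(r)$ solves the equation if
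\begin{equation}\label{F}
(\Delta F')'-2iHF'=\big(iH'+\lambda+a^2\omega^2-2am\omega+\mu^2r^2\big)F .
\end{equation}
For $r>r_+$ write $R=Fe^{-i\int H/\Delta}$. Then \eqref{F} becomes
\begin{equation}\label{R}
(\Delta R')'=WR,\qquad W=\lambda+a^2\omega^2-2am\omega+\mu^2r^2-H^2/\Delta .
\end{equation}
We need a solution with $F$ analytic at $r_+$ and $R$ exponentially decaying. We shall use the identity
\begin{equation}\label{monotone}
\big(\Re(\Delta R'\overline R)\big)'=\Delta|R'|^2+(\Re W)|R|^2 .
\end{equation}

\emph{Step 1. The solution near the horizon.} Let $d=r_+-r_-$ and $r=r_++d\xi/N^2$. Let $F$ be the analytic solution of \eqref{F} with $F(r_+)=1$. As $\ell\to\infty$, equation \eqref{F} divided by $N^2$ tends to
\[
\xi F_{\xi\xi}+(1+\nu)F_\xi=F,\qquad \nu=-2iH(r_+)/d .
\]
For $\omega$ near $\mu$, $\nu$ is close to the imaginary axis. The power series of $F$ therefore converges, locally uniformly in $\xi$ and uniformly in $\omega$, to a constant multiple $F_0$ of $\xi^{-\nu/2}I_\nu(2\sqrt\xi)$.

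The function $F_0$ is unbounded on $\xi>0$. So there are arbitrarily large $\xi_1$ with $(|F_0|^2)_\xi(\xi_1)>0$ for $\omega=\mu$. Fix such a $\xi_1$ and put $r_1=r_++d\xi_1/N^2$. If $\xi_1$ is large enough, then for large $\ell$
\begin{equation}\label{barrier1}
\Re W\ge N^2-C-CN^2/\xi_1>0\qquad\text{on }[r_1,r_++1].
\end{equation}
Denote the corresponding solution of \eqref{R} by $R_-$, and set
\[
w(\omega)=\frac{\Delta R_-'}{R_-}(r_1)=\frac{\Delta F'}{F}(r_1)-iH(r_1).
\]
On a neighbourhood of $\mu$ independent of $\ell$, the function $w$ is holomorphic, $w$ and $w'$ are bounded, and $\Re w>0$. For real $\omega$, the flux $\Im(\Delta R_-'\overline{R_-})$ is constant in $r$. With $|R_-|=|F|$, it equals $-H(r_+)$, which is positive by the choice of $m$. Thus
\begin{equation}\label{flux}
\Im w(\omega)>0\qquad\text{for real }\omega\text{ near }\mu .
\end{equation}

\emph{Step 2. A mode in the potential well.} Let $Z=M\mu^2$. We parametrize $\omega$ near $\mu$, and $r$, by
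\[
\kappa^2:=\mu^2-\omega^2=\frac{Z^2}{N^2}\Big(1-\frac EN\Big),\quad |E-1|\le1,\qquad
r=\frac{N^2}{Z}\Big(1+\frac{s}{\sqrt N}\Big).
\]
For $r\ge r_++1$ we have $H^2/\Delta=\omega^2(r^2+2Mr)+O(1)$. Hence $W=N^2+\kappa^2r^2-2Zr+O(1+|\kappa|^2r)$, that is,
\begin{equation}\label{well}
\frac WN=s^2-E\Big(1+\frac{s}{\sqrt N}\Big)^2+O\Big(\frac{1+|s|}{N}\Big).
\end{equation}
By \eqref{barrier1} and \eqref{well}, $\Re W>0$ on $\{r\ge r_1,\ |s|\ge3\}$ for large $\ell$. By \eqref{monotone} and $\Re w>0$, the function $|R_-|$ is increasing from $r_1$ up to $s=-3$.

Since $\kappa^2$ is not negative real, \eqref{R} has an exponentially decaying solution $R_+$, unique up to a factor. By \eqref{monotone}, $|R_+|$ is decreasing on $s\ge3$. Normalize $R_\pm=1$ at $s=\pm3$. Both solutions are then holomorphic in $E$.

In the variable $s$, \eqref{R} reads $(Z^2N^{-4}\Delta R_s)_s=(W/N)R$. On bounded intervals it tends to
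\begin{equation}\label{oscillator}
R_{ss}=(s^2-E)R .
\end{equation}
Take any sequence $\ell\to\infty$ with $E$ convergent, and rescale $R_-$ to have Cauchy data of unit length at $s=-3$. A subsequence converges to a nonzero solution of \eqref{oscillator} whose modulus is nondecreasing on $(-\infty,-3]$. This limit is the solution which decays at $-\infty$, and it does not vanish at $s=-3$. The same argument applies to $R_+$.

It follows that the Wronskian of $R_-$ and $R_+$ at $s=0$ converges, uniformly in $E$, to that of the two decaying solutions of \eqref{oscillator}. On $|E-1|\le1$ the latter vanishes exactly at $E=1$. By Hurwitz's theorem, for every large $\ell$ there is $E$ near $1$ for which $R:=R_-$ is a multiple of $R_+$.

\emph{Step 3. The sign of $\Im\omega$.} Multiply \eqref{R} by $\overline R$, integrate over $(r_1,\infty)$ and take imaginary parts:
\[
\Im w(\omega)\,|R(r_1)|^2+\int_{r_1}^\infty(\Im W)|R|^2dr=0 .
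\]
We have $\Im w(\omega)=\Im w(\Re\omega)+O(|\Im\omega|)$. Also $\Im W=-J\Im\omega$, where $J=2(r^2+a^2)\Delta^{-1}\Re H+O(1)$ is real. Therefore
\begin{equation}\label{sign}
\Im w(\Re\omega)\,|R(r_1)|^2=\Im\omega\Big(\int_{r_1}^\infty J|R|^2dr+O(1)|R(r_1)|^2\Big).
\end{equation}
There is a fixed $r_2$ such that $J\ge\mu r^2$ for $r\ge r_2$, and $|J|\le C/\Delta$ on $[r_1,r_2]$. Since $|R|$ increases on $[r_1,N^2/(2Z)]$, the bracket in \eqref{sign} is at least
\[
(cN^6-C\log N)\,|R(r_2)|^2>0 .
\]
The left side of \eqref{sign} is positive by \eqref{flux}. Hence $\Im\omega>0$.

Finally, $F$ is analytic on $(r_-,\infty)$. For $r\ge4M$, $f$ is a constant multiple of $e^{-i\omega t+im\varphi}\Theta R$. Thus $f_0\in\cS_m$.
\end{proof}

\section{The estimates of the stationary problem}\label{sect4}

In this section $m$ is fixed. The operator $P(\zeta)$ acts either on functions, with $K$ arbitrary, or on one-forms or symmetric $2$-tensors, with $K$ Ricci-flat and linearly stable. In all cases $\cL_K\ge0$ on every block. We allow $K$ to be a point.

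\begin{lemma}\label{lem:apriori}
There is $k_0$ with the following property. For $k\ge k_0$ and $\Im\zeta>0$ there is $C$ such that
\begin{equation}\label{apriori}
\|u\|_{k+1,k}\le C\big(\|P(\zeta)u\|_{k,k}+\|u\|_{H^k(r\le C)}\big),\qquad u\in\cS_m .
\end{equation}
\end{lemma}

\begin{proof}
On the Cartesian components of $u\in\cS_m$, the derivative $\p_\varphi$ acts as $im$ plus a constant matrix. We use this in all the terms of \eqref{Kerr} except for the Laplacian of $\SS^2$. On bounded ranges of $r$, the operator $\cP=-\varrho^2P(\zeta)$ then agrees on $\cS_m$ with
\begin{equation}\label{form}
\Delta\p_r^2+D+(b+A_1)\p_r+A_2\cdot\nabla'+A_3,\qquad D=\Delta_{\SS^2}+\varrho^2\nabla^A\nabla_A .
\end{equation}
Here $\nabla'$ denotes derivatives along $\SS^2\times K$, and the $A_j$ are smooth matrices. The matrices $A_1,A_2$ do not depend on $\zeta$. The coefficient $b$ is scalar, and for $r\le3M$ it equals $-2i\zeta(r^2+a^2-\Delta)=-4iMr\zeta$. So $\Re b\ge0$ there. Put $x=r-r_+$, and let $\eta>0$ be small, to be fixed after $k$ and $\zeta$.

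\emph{i) The region $x\ge\eta/2$.} The operator \eqref{form} is elliptic for $x>0$. For large $r$, $P(\zeta)$ differs from $-\Delta_{\R^3}+\cL_K-\zeta^2$ by a second order operator whose coefficients are $O(r^{-1})$ with all derivatives. Since $\cL_K\ge0$ and $\zeta^2\notin[0,\infty)$, this model operator is invertible from $H^{k+1}$ to $H^{k-1}$. Conjugation by $r^k$ only adds $O(r^{-1})$ terms. Hence the part of $\|u\|_{k+1,k}$ in $x\ge\eta/2$ is bounded by the right side of \eqref{apriori}.

\emph{ii) The region $|x|\le\eta$.} By i), we may cut off $u$ and assume that it vanishes for $x\ge\eta$. In this step all norms are taken over $|x|\le\eta$. We solve \eqref{form} for $Du$, and use the ellipticity of $D$ on $\SS^2\times K$ together with $|\Delta|\ls\eta$. This gives
\begin{equation}\label{tangential}
\|\nabla'^2u\|_{H^{k-1}}\le C\big(\|\cP u\|_{H^{k-1}}+\eta\|u\|_{H^{k+1}}+\|u\|_{H^k}\big),
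\end{equation}
with $C$ independent of $\eta$.

It remains to estimate the first derivatives of $z=\p_r^ku$. It solves
\begin{equation}\label{commuted}
\Delta z''+(k\Delta'+b+A_1)z'+Dz+A_2\cdot\nabla'z=e,
\end{equation}
where $\|e\|_{L^2}\le C(\|\cP u\|_{H^k}+\|\nabla'^2u\|_{H^{k-1}}+\|u\|_{H^k})$. Let
\[
q(z)=\int_{\SS^2\times K}\big(|\nabla_{\SS^2}z|^2+\varrho^2|\nabla_Kz|^2\big)
\]
be the quadratic form of $-D$. Its coefficients are nondecreasing in $r$. Take the real part of the $L^2$ product of \eqref{commuted} with $e^xz'$ and integrate by parts in $r$. At $x=-\eta$ the boundary terms are $\frac12e^{x}\big(-\Delta\|z'\|^2+q(z)\big)\ge0$. Dropping them, we obtain
\[
\int e^x\Big[\big((k-\tfrac12)\Delta'-\tfrac12\Delta-C_0\big)\|z'\|^2+\tfrac14q(z)\Big]dr\le\int e^x\|e\|\,\|z'\|\,dr .
\]
Here $\|\cdot\|$ is the norm of $L^2(\SS^2\times K)$. We have used $\Re b\ge0$, and $C_0$ depends only on $A_1$ and $A_2$.

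Since $\Delta'(r_+)>0$, the coefficient of $\|z'\|^2$ is at least $1$ for $k\ge k_0$, with $k_0$ independent of $\zeta$. Thus $\|z'\|_{L^2}+\|\nabla'z\|_{L^2}\ls\|e\|_{L^2}$. We add \eqref{tangential} and take $\eta$ small enough to absorb the term $\eta\|u\|_{H^{k+1}}$. This gives the bound on $|x|\le\eta$.

\emph{iii) The region $r_0\le r\le r_+-\eta/2$.} Here $\Delta<0$, and \eqref{form} is a wave operator with time variable $-r$. Its energy inequality bounds the $H^{k+1}$ norm of $u$ by the $H^k$ norm of $\cP u$ and the $H^{k+1}$ norm of $u$ on $-\eta\le x\le-\eta/2$. The latter was estimated in ii).
\end{proof}

Let $Y_k$ be the completion of $\cS_m$ in $\|\cdot\|_{k,k}$. Let $X_k$ be its completion in $\|u\|_{k+1,k}+\|P(i)u\|_{k,k}$. Since $P(\zeta)-P(i)$ has order one, $P(\zeta):X_k\to Y_k$ is bounded and is a polynomial in $\zeta$.

\begin{lemma}\label{lem:meromorphic}
For $k\ge k_0$ and $\Im\zeta>0$, the operator $P(\zeta):X_k\to Y_k$ is Fredholm of index zero. Its inverse is meromorphic in $\Im\zeta>0$, and the Laurent coefficients of the inverse map $\cS_m$ to $\cS_m$.
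\end{lemma}

\begin{proof}
By \eqref{apriori} and Rellich's theorem, $P(\zeta)$ has closed range and finite-dimensional kernel. Its index is therefore constant on the half-plane.

Let $\Im\zeta>\max(C_k,C_{k+1})$, with the constants of \eqref{energy} for $\cL$. Apply \eqref{energy} to $e^{-i\zeta t}u$ and let $t_1\to-\infty$. This gives $\|u\|_{k+1,k}\ls\|P(\zeta)u\|_{k,k}$, so $P(\zeta)$ is injective.

For $f\in\cS_m$, solve $\cL U=e^{-i\zeta t}f$ with zero data at time $t_1$, and let $t_1\to-\infty$. By \eqref{energy}, the limit is the unique solution with $E_{k+1}\ls e^{t\Im\zeta}$. By uniqueness and invariance under $\p_t$ and $\p_\varphi$, it has the form $e^{-i\zeta t}u$, where $u$ has azimuthal number $m$ and $\|u\|_{k+2,k}<\infty$. Hence $u\in X_k$. The range is dense, and so $P(\zeta)$ is invertible.

Thus the index is zero, and the analytic Fredholm theorem applies. The inverses for different $k$ agree on $\cS_m$ for large $\Im\zeta$, and hence everywhere. This proves the last assertion.
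\end{proof}

\begin{lemma}\label{lem:massless}
Let $\Im\zeta>0$, and let $u\in\cS_m$ be a function or a one-form on Kerr with $P(\zeta)u=0$. Then $u=0$.
\end{lemma}

\begin{proof}
On one-forms, $P(\zeta)$ has dense range by Lemma \ref{lem:AHW} and index zero by Lemma \ref{lem:meromorphic}. So it is injective. If $u$ is a function, apply this to the one-form $d(e^{-i\zeta t}u)$.
\end{proof}

\section{The approximate solutions}\label{sect5}

Fix $\gamma>0$. For $n\ge1$, let $\cE_n$ be the space of finite sums of tensor fields
\[
t^je^{-i\zeta t}u,\qquad j\ge0,\quad \Im\zeta=n\gamma,\quad u\in\cS_m,\quad m\in\Z .
\]
It is closed under complex conjugation and differentiation, and products map $\cE_n\times\cE_{n'}$ to $\cE_{n+n'}$. Its elements are $\cO(e^{\beta t})$ for all $\beta<n\gamma$. An element which is $\cO(e^{\beta t})$ for some $\beta>n\gamma$ is zero.

\begin{lemma}\label{lem:solve}
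In the setting of Section \ref{sect4}, for every $S\in\cE_n$ there is $h\in\cE_n$ with $\cL h=S$.
\end{lemma}

\begin{proof}
For $S=t^je^{-i\zeta_0t}u$ take
\[
h=i^jj!\,\operatorname*{Res}_{\zeta=\zeta_0}\ \frac{e^{-i\zeta t}P(\zeta)^{-1}u}{(\zeta-\zeta_0)^{j+1}} .
\]
By Lemma \ref{lem:meromorphic}, $h\in\cE_n$. Applying $\cL$ under the residue gives $S$.
\end{proof}

From now on in this section, $K$ is Ricci-flat and linearly stable. The next lemma removes the gauge condition.

\begin{lemma}\label{lem:gauge}
Let $S\in\cE_n$ be a symmetric $2$-tensor with $\delta GS=0$. Then there is $h\in\cE_n$ with $D\Ric(h)=S$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:solve}, choose $\tilde h\in\cE_n$ with $\cL\tilde h=2S$, and set $V=\delta G\tilde h$. Then $\cL V=2\delta GS=0$. It is enough to find a symmetric $\psi\in\cE_n$ with
\begin{equation}\label{psi}
\cL\psi=0,\qquad\delta\psi=V .
\end{equation}
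Indeed, $h=\tilde h-G^{-1}\psi$ then satisfies $\cL h=2S$ and $\delta Gh=0$, and \eqref{DRic} applies.

\emph{i) The massless part.} The average of $V_\alpha$ over $K$ is a one-form on Kerr. The $L^2(K)$ products of $V_A$ with the harmonic one-forms of $K$ are functions on Kerr. Each of these fields lies in $\cE_n$ and solves the wave equation on Kerr. For each pair $(\zeta,m)$, the coefficient of the highest power of $t$ lies in the kernel of $P(\zeta)$, so it is zero by Lemma \ref{lem:massless}. Hence all these fields vanish.

\emph{ii) The components $V_\alpha$.} By i), $\cL_K^{-1}V_\alpha$ is well defined with mean zero on $K$. Define $\psi^{(1)}$ by
\[
\psi^{(1)}_{\alpha A}=\psi^{(1)}_{A\alpha}=\nabla_A\cL_K^{-1}V_\alpha,\qquad \psi^{(1)}_{\alpha\beta}=0,\qquad\psi^{(1)}_{AB}=0 .
\]
Then $\cL\psi^{(1)}=0$ by the commutation rules of Section \ref{sect2}, and
\[
(\delta\psi^{(1)})_\alpha=V_\alpha,\qquad(\delta\psi^{(1)})_A=-\nabla_A\nabla^\alpha\cL_K^{-1}V_\alpha .
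\]
So $V'=V-\delta\psi^{(1)}$ has only components along $K$ and satisfies $\cL V'=0$. It is orthogonal to the harmonic one-forms of $K$, by i) and because the last expression is exact on $K$.

\emph{iii) The components $V_A$.} The operator $\delta_K\delta_K^*$ is elliptic and self-adjoint on $K$. Its kernel consists of the Killing forms, which are the harmonic ones. We may therefore define
\[
\psi^{(2)}=\delta_K^*(\delta_K\delta_K^*)^{-1}V' .
\]
This tensor has only components $\psi^{(2)}_{AB}$. It satisfies $\cL\psi^{(2)}=0$ and $\delta\psi^{(2)}=V'$.

All the operators used preserve $\cE_n$. Thus $\psi=\psi^{(1)}+\psi^{(2)}$ solves \eqref{psi}.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $h_1\in\cE_1$ be real with $D\Ric(h_1)=0$. Then there is a smooth metric $g_*$, defined for all sufficiently negative $t$, such that
\[
g_*=g_0+h_1+\cO(e^{3\gamma t/2}),\qquad \Ric(g_*)=\cO(e^{\beta t})\quad\text{for every }\beta .
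\]
\end{lemma}

\begin{proof}
Suppose that we have real $h_j\in\cE_j$, $j<n$, such that $g_{n-1}=g_0+h_1+\dots+h_{n-1}$ satisfies
\begin{equation}\label{induction}
\Ric(g_{n-1})=S_n+\cO(e^{(n+1/2)\gamma t}),\qquad S_n\in\cE_n .
\end{equation}
This is true for $n=2$ by Taylor's formula, since the coefficients of the expansion of $\Ric$ at $g_0$ are invariant under $\p_t$ and $\p_\varphi$.

The contracted Bianchi identity for $g_{n-1}$ gives $\delta GS_n=\cO(e^{(n+1/2)\gamma t})$. As $\delta GS_n\in\cE_n$, it vanishes. By Lemma \ref{lem:gauge} there is $h_n\in\cE_n$ with $D\Ric(h_n)=-S_n$, and we may take it real. Taylor's formula then gives \eqref{induction} with $n+1$ in place of $n$.

Let $\chi(t)$ be a cutoff which equals $1$ for $t\le-1$ and $0$ for $t\ge0$. Choose $T_n$ so large that
\[
\|\p_t^i(\chi(t+T_n)h_n)\|_{n,n}\le2^{-n}e^{(n-1/2)\gamma t}\qquad\text{for }i\le n .
\]
Then $g_*=g_0+h_1+\sum_{n\ge2}\chi(t+T_n)h_n$ satisfies $g_*-g_n=\cO(e^{(n+1/2)\gamma t})$ for every $n\ge1$. Together with \eqref{induction}, this proves the lemma.
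\end{proof}

\section{Proofs of the theorems}\label{sect6}

\subsection{Proof of Theorem \ref{thm1}}

\emph{Step 1. The linear perturbation.} In case $(A_1)$, the space of tensors $Y_{AB}$ on $K$ with $\delta_KY=0$ and $\tr Y=0$ is infinite-dimensional, because $\dim K\ge3$ \cite{BEM}. It is invariant under the elliptic operator $\cL_K$. So it contains a real $Y\ne0$ with $\cL_KY=\mu^2Y$ and $\mu>0$. Take $f$ from Lemma \ref{lem:mode} for this $\mu$, and put
\[
\gamma=\Im\omega,\qquad h_1=(\Re f)\,Y .
\]

In case $(A_2)$, let $Y\neq0$ be a real function with $\cL_KY=\mu^2Y$. Take $B$ and $\gamma$ from Lemma \ref{lem:GL}, and put $h_1=Y B$. For the circle of radius $R$ the values of $\mu$ are $j/R$. The intervals $[\frac52jM,\frac{20}3jM]$, $j\ge1$, cover $[\frac52M,\infty)$, which proves the last sentence of $(A_2)$.

In both cases $h_1\in\cE_1$, $\cL h_1=0$, $\delta h_1=0$ and $\tr h_1=0$. Thus $D\Ric(h_1)=0$. Let $g_*$ be given by Lemma \ref{lem:approx}.

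\emph{Step 2. The exact solution.} We use the wave-map gauge with background $g_*$. Put
\[
V_b=-g_{bc}\,g^{de}\big(\Gamma^c_{de}(g)-\Gamma^c_{de}(g_*)\big),
\]
and consider the reduced equation
\begin{equation}\label{reduced}
\Ric(g)+\delta_g^*V=0 .
\end{equation}
Its principal part is $-\frac12g^{bc}\nabla_b\nabla_cg$, and $V=0$ when $g=g_*$. So \eqref{reduced} is a system of the form \eqref{system} for $U=g-g_*$, with source $2\Ric(g_*)$. Lemma \ref{lem:exact} gives a solution for $t\le t_0$ with $U=\cO(e^{\beta t})$ for every $\beta$.

The same bounds then hold for $V$. The Bianchi identity applied to \eqref{reduced} gives the linear equation $\Box_gV_b+\Ric(g)_b{}^cV_c=0$. By the last assertion of Lemma \ref{lem:exact}, $V=0$. Therefore
\begin{equation}\label{expansion}
\Ric(g)=0,\qquad g=g_0+h_1+\cO(e^{3\gamma t/2}).
\end{equation}
This gives (i) of Definition \ref{def:unstable}, with $\gamma/2$ in place of $\gamma$.

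\emph{Step 3. The curvature is not that of a product.} Say that a Lorentzian metric \emph{splits at} $p$ if there is a $4$-plane in $T_p\cM$ which contains a nonzero causal vector and is invariant under all the curvature endomorphisms $R(X,X')$. A metric $g'$ as in Definition \ref{def:unstable} splits at every point. The Grassmannian is compact, so splitting at $p$ is a closed condition on the $2$-jet of the metric. It is therefore enough to find one point $p$ with $r(p)>2M$ at which $g$ does not split.

For $g_0$ the mixed endomorphisms $R(\p_\alpha,\p_A)$ vanish. Denote their linearizations in the direction $h_1$ by $\dot R(\p_\alpha,\p_A)$. Up to the sign convention,
\begin{equation}\label{mixed}
\dot R_{\alpha A\beta B}=-\tfrac12\big(\nabla_\alpha\nabla_\beta(h_1)_{AB}+\nabla_A\nabla_B(h_1)_{\alpha\beta}\big).
\end{equation}
In case $(A_1)$, the trace of \eqref{mixed} in $\alpha,\beta$ is $-\frac12\mu^2(\Re f)Y_{AB}$. In case $(A_2)$, its trace in $A,B$ is $\frac12\mu^2YB_{\alpha\beta}$. The fields $f$ and $B$ are nonzero and analytic in $r>4M$. Hence there are $q\in\Sigma$ with $r(q)>4M$ and times $t_n\to-\infty$ such that
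\begin{equation}\label{lower}
e^{-\gamma t_n}\dot R_{\alpha A\beta B}(t_n,q)\ \text{ converges to a nonzero tensor.}
\end{equation}

Suppose that $g$ splits at all the points $(t_n,q)$, with planes $\Pi_n$. Identify the tangent spaces by time translation. Along a subsequence, $\Pi_n$ tends to a $4$-plane $\Pi$ which contains a nonzero causal vector and is invariant under the curvature of $g_0$.

The curvature operator of Kerr is invertible on two-forms. Its eigenvalues are nonzero multiples of $M(r\pm ia\cos\theta)^{-3}$. Its endomorphisms therefore span $\mathfrak{so}(1,3)$, which acts irreducibly on the tangent space $\Pi_0$ of Kerr and trivially on that of $K$. A nonzero causal vector has a nonzero component in $\Pi_0$. It follows that $\Pi=\Pi_0$.

By \eqref{expansion}, at $(t_n,q)$ we have
\[
e^{-\gamma t_n}R^g(\p_\alpha,\p_A)=e^{-\gamma t_n}\dot R(\p_\alpha,\p_A)+o(1).
\]
The left side preserves $\Pi_n$. Passing to a further subsequence, the limit of the right side preserves $\Pi_0$. This says that the limit in \eqref{lower} is zero, which is a contradiction. So $g$ does not split at some $p=(t_n,q)$, and (ii) holds. \qed

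\subsection{Proof of Theorem \ref{thm2}}

Let $Y$ be a nonconstant real eigenfunction of the Laplacian on $K$, with eigenvalue $\mu^2$. Take $f$ from Lemma \ref{lem:mode}, and put $\gamma=\Im\omega$ and $u_1=(\Re f)Y\in\cE_1$. Then $\Box u_1=0$.

Suppose that $u_1+\dots+u_{n-1}$, with $u_j\in\cE_j$, solves \eqref{QWE} up to an element of $\cE_n$ and an error $\cO(e^{(n+1/2)\gamma t})$. Lemma \ref{lem:solve} for functions gives a real $u_n\in\cE_n$ which cancels that element, and Taylor's formula gives the same statement for $n+1$. Summing as in Lemma \ref{lem:approx}, we obtain $u_*=u_1+\cO(e^{3\gamma t/2})$ which solves \eqref{QWE} up to an error $\cO(e^{\beta t})$ for every $\beta$.

The equation for $u-u_*$ has the form \eqref{system}. By Lemma \ref{lem:exact}, \eqref{QWE} has a solution $u=u_1+\cO(e^{3\gamma t/2})$. In particular $u=\cO(e^{\gamma t/2})$. Since $\nabla u_1$ has size $e^{\gamma t}$ along a sequence of points $(t_n,q)$ with $r(q)>2M$ and $t_n\to-\infty$, the gradient $\nabla u$ does not vanish identically in $r>2M$. The data of $u$ on $t=-T$ tend to zero in every norm $\|\cdot\|_{j,k}$ as $T\to\infty$, and they all have the same solution $u$. \qed

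\end{document}
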